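\documentclass[a4paper]{article}

\usepackage{latexsym}
\usepackage{amsfonts}
\usepackage{amsmath}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\setR}{\mathbb{R}}
\newcommand{\setC}{\mathbb{C}}
\newcommand{\setQ}{\mathbb{Q}}
\newcommand{\setF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\dD}{\mathrm{d}}
\newcommand{\eop}{\hfill$\Box$\medskip}

\begin{document}

\title{Poisson Structures on $\setR^3$ without an algebraic Quantization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that there are polynomial Poisson structures on $\setR^3$ which are
not the classical limit of any finitely generated algebra, even after a
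birational change of variables. The obstruction is attached to the curves of
zeros of an arbitrary Poisson threefold. We give a generalization to
symplectic varieties of every even dimension $\geq4$.
\end{abstract}

\vspace{1cm}

Every Poisson manifold carries a star product \cite{Kon03}. This algebra is a
formal object: for a polynomial bracket the commutator of two coordinates is a
series in $\hbar$ whose coefficients may have unbounded degree. The cases which
were understood before the general theorem are better behaved. Linear Poisson
structures are quantized by enveloping algebras \cite{Dri83,Gutt83}, and
quadratic ones in three dimensions by quadratic algebras \cite{DM}. The
integrable structures on $\setR^3$, whose star products were constructed by
Nowak \cite{Nowak}, are in the polynomial case quantized by three polynomial
commutation relations \cite{ABHHS,EG}. Such algebras make sense without a
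completion, and they are the quantizations studied in ring theory
\cite{Goodearl}. Kontsevich \cite{Kon01} constructed finitely generated
quantizations for Poisson varieties with a suitable compactification. It is
natural to ask whether every polynomial bracket has one. We show in this letter
that the answer is no. The negative results known to us are of another kind.
They concern nonreduced algebras \cite{Mathieu} or the shape of universal
formulas \cite{Dito,Willwacher}, whereas ours excludes all finitely generated
quantizations of one given bracket.

We work over $\setC$. Our negative statements imply the corresponding ones over
$\setR$ by extension of scalars.

\begin{definition}
  An algebraic quantization of a finitely generated Poisson algebra $B$ is a
  finitely generated associative $\setC[[\hbar]]$-algebra $A$ without
  $\hbar$-torsion, together with an isomorphism $A/\hbar A\cong B$ under which
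  $[a,b]/\hbar$ reduces to $\{a,b\}$.
\end{definition}
No closure is taken in the word ``generated''. Finitely generated flat algebras
over $\setC[\hbar]$ or $\setC[q^{\pm1}]$ are included by a change of base. For
$B=\setC[x_1,\ldots,x_n]$ there is a simple test. Let $A$ be a finitely
generated subalgebra of a formal quantization of $B$, and suppose that
$A/\hbar A$ is commutative and generated by lifts of $x_1,\ldots,x_n$. Then $A$
is an algebraic quantization, since $B\to A/\hbar A\to B$ is the identity and
the first map is onto.

In three dimensions we write $\{a,b\}=\vec P\cdot(\vec\nabla a\times\vec\nabla
b)$. The structure is {\em integrable} if $\vec P=\vec\nabla\varphi$. Let us
recall why it then has an algebraic quantization for polynomial $\varphi$
\cite{ABHHS,EG}. Lift $\varphi$ to a noncommutative polynomial $\Phi$ and impose
$r_l:=[X_m,X_n]-\hbar\,\partial_l\Phi=0$, where $(l,m,n)$ is a cyclic
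permutation of $(1,2,3)$ and $\partial_l$ is the cyclic derivative. Modulo any
power of $\hbar$ the only ambiguity of reordering is $X_3X_2X_1$, and the
identity $\sum_l[X_l,r_l]=0$ resolves it. So the ordered monomials are a basis
\cite{Bergman}, and the test applies. Nowak observed that his construction breaks
down for the more general structures $\psi\vec\nabla\varphi$. Our examples are
locally of this form.

Let $X$ be a smooth irreducible algebraic threefold with a Poisson structure
which vanishes on an irreducible curve $Y$. Let $R$ be the local ring of $X$
along $Y$, $\fn$ its maximal ideal and $F=R/\fn$ the function field of $Y$.
Choose $x\in R$ nonconstant on $Y$. Since $\{R,R\}\subset\fn$, the map
$\{\,\cdot\,,x\}$ induces an $F$-linear endomorphism of $\fn/\fn^2$. We call $Y$
a {\em curve of irrational type} if the eigenvalues are $f$ and $cf$ with
$f\neq0$ and a constant $c\in\setC\setminus\setQ$. Then $f\in F$, because the
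trace is $(1+c)f$. We put
\begin{equation}\label{deftheta}
  v~=~f\,\partial_x~~,\qquad \theta~=~\frac{\dD x}{f}~~.
\end{equation}
Up to a constant factor $v$ is the restriction to $Y$ of the modular vector
field, which was studied on such curves in \cite{GP}. Poles and residues of
$\theta$ are taken on the smooth projective model of $Y$. Our main result is
the following:

\begin{theorem}\label{main}
  Let $Y\subset X$ be a curve of irrational type. Suppose that some finitely
  generated Poisson algebra whose field of fractions is the Poisson field
  $\setC(X)$ has an algebraic quantization. Then either all residues of $\theta$
  vanish, or all poles of $\theta$ are simple and the ratios of its residues are
  rational.
\end{theorem}

\noindent Examples:
\begin{itemize}
  \item The quartic Poisson bracket on $\setR^3$
  \[
    \{y,x\}=x^2(1+x)\,z~,\quad \{z,x\}=x^2(1+x)(y+z)~,\quad\{y,z\}=0
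  \]
  has no algebraic quantization. On the $x$-axis the eigenvalues are
  $\frac12(1\pm\sqrt5)\,x^2(1+x)$, and $\theta$ has a double pole at $0$ and a
  nonzero residue at $-1$.

  \item Let $\varphi_1,\varphi_2$ be polynomials whose zero sets meet
  transversally at the general point of a curve $Y$, let $c\notin\setQ$, and put
  \[
    \vec P~=~\psi\,(c\,\varphi_2\vec\nabla\varphi_1-\varphi_1\vec\nabla\varphi_2)
    ~=~\psi\varphi_1\varphi_2\,\vec\nabla(c\log\varphi_1-\log\varphi_2)~~.
  \]
  Fix $d\geq3$. For all polynomials $\psi$ of degree $\leq d$ outside countably
  many proper subvarieties there is no algebraic quantization. Indeed, here
  $v=\psi\,\vec\nabla\varphi_1\times\vec\nabla\varphi_2$. The triples consisting
  of $\psi$ and two simple zeros of $\psi|_Y$ at general points of $Y$ form an
  irreducible variety, which is \'etale over the space of all $\psi$. The ratio
  of the two residues of $\theta$ is a nonconstant function on it, because the
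  derivatives of $\psi$ at two points can be prescribed.
\end{itemize}

{\bf Proof:}
We first degenerate $X$ to the normal bundle of $Y$, then reduce modulo a prime
$p$, and finally show that a quantization in characteristic $p$ restricts the
$p$-th power of $v$. Reduction modulo large primes is borrowed from the theory of
$p$-curvature \cite{Katz} and its use for the Weyl algebra \cite{BKK}; see also
\cite{BK}. The idea of reading off automorphisms of a curve from a noncommutative
algebra goes back to \cite{ATV}.

We need two variants of the definition. An algebraic quantization {\em of order
$e$} is a finitely generated $\setC[[s]]$-algebra without $s$-torsion which
reduces to $B$ and satisfies $[a,b]\equiv\hbar\{a,b\}$ modulo $s\hbar$, where
$\hbar=s^e$. A {\em deformation} of a Poisson algebra $B$ over a field $\kappa$
is a $t$-adically complete $\kappa[[t]]$-algebra $\cA$ without $t$-torsion, with
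$\cA/t\cA=B$, such that
\begin{equation}\label{comm}
  [a,b]~\equiv~\hbar\,\{a,b\}\pmod{t\hbar}
\end{equation}
for some fixed element $0\neq\hbar\in t\kappa[[t]]$.

These notions can be localized if $B$ is a domain. In $\cA/t^n\cA$ the elements
with nonzero image in $B$ are not zero divisors, and they satisfy the Ore
condition because $\ad(a)^n=0$. Inverting them and passing to the limit gives a
deformation of the field of fractions of $B$; the congruence (\ref{comm})
persists since $[a^{-1},b]=-a^{-1}[a,b]a^{-1}$. Apply this to the completion of
an algebraic quantization $A$, and let $a\in A$ lift $h\neq0$. The subalgebra
generated by $a^{-1}$ and the image of $A$ is an algebraic quantization of
$B[1/h]$, since modulo $\hbar$ it is a quotient of $B[1/h]$ which maps back onto
$B[1/h]$.

\begin{lemma}\label{degenerate}
  Let $B$ have an algebraic quantization. Let $\cR\subset B[s^{\pm1}]$ be a
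  finitely generated Poisson $\setC[s]$-subalgebra with
  $\cR[1/s]=B[s^{\pm1}]$. Then $\cR/s\cR$ has an algebraic quantization of some
  order $e$.
\end{lemma}

{\bf Proof of the lemma:}
Let $a_1,\ldots,a_r$ generate the quantization $A$. Choose finitely many
$y_i\in A[s^{\pm1}]$ whose reductions modulo $\hbar$ lie in $\cR$ and generate it
over $\setC[s]$. We include among them the elements $s^Ma_j$ for a large $M$. Let
$r_\mu$ be finitely many polynomials over $\setC[s]$ which generate the relations
of $\cR$, and let polynomials $p_{ij}$ represent the brackets of the generators.
We substitute the $y_i$ into ordered monomials. Then $r_\mu(y)$ is divisible by
$\hbar$, and $[y_i,y_j]-\hbar p_{ij}(y)$ by $\hbar^2$, in $A[s^{\pm1}]$.

Put $\eta=\hbar s^{-N}$, and let $A''$ be the $\setC[[\hbar]]$-subalgebra
generated by $s$, $\eta$ and the $y_i$. For large $N\geq1$ we have
\begin{equation}\label{rescaled}
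  r_\mu(y)\in\eta A''~,\qquad [y_i,y_j]-\hbar\,p_{ij}(y)\in\hbar\eta A''~~.
\end{equation}
Hence $A''/\eta A''$ is a quotient of $\cR$. Reduction modulo $\hbar$ in
$A[s^{\pm1}]$ maps it back onto $\cR$, so $A''/\eta A''=\cR$.

Let $A'=A''/(\eta-s)$. In this algebra $\hbar=s^{N+1}$, so it is a finitely
generated $\setC[[s]]$-algebra. We have $A'/sA'=\cR/s\cR$, and (\ref{rescaled})
gives the congruence for commutators. It remains to exclude $s$-torsion. Suppose
$sw=(\eta-s)w'$ in $A''$. Then $s(w+w')=\eta w'$. Since $s$ is not a zero divisor
in $\cR$, we get $w+w'=\eta w''$. Thus $w'=sw''$ and $w=(\eta-s)w''$.
\eop

\begin{lemma}\label{reduce}
  Let the domain $B$ have an algebraic quantization of order $e$. For every
  sufficiently large finitely generated subring $S\subset\setC$, and a model
  $B_S$ of the Poisson algebra $B$ over $S$, the following holds. For every
  maximal ideal $\fm\subset S$, outside finitely many residue characteristics,
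  there is an algebraically closed field $\kappa\supset S/\fm$ such that
  $B_S\otimes_S\kappa$ has a deformation.
\end{lemma}

{\bf Proof of the lemma:}
Any two models agree after enlarging $S$, and the conclusion persists when $S$ is
enlarged. So it suffices to find one pair $(S,B_S)$.

Let $a_1,\ldots,a_r$ generate the quantization $A$. Their images give a
presentation $B=\setC[y]/(r_\mu)$ with brackets $\{y_i,y_j\}=p_{ij}(y)$. Choose a
finitely generated ring $S_0\subset\setC$ such that $B_0=S_0[y]/(r_\mu)$ is a
Poisson algebra with these brackets and a free $S_0$-module. This is possible by
generic freeness. Let polynomials $b_\nu(y)$ over $S_0$ represent a basis. In $A$
we have
\begin{equation}\label{relations}
  r_\mu(a)=s\,Q_\mu(a)~,\qquad
  [a_i,a_j]=s^e\big(p_{ij}(a)+s\,Q_{ij}(a)\big)
\end{equation}
with noncommutative polynomials $Q_\mu,Q_{ij}$ over $\setC[[s]]$. Let
$T\subset\setC[[s]]$ be the ring generated by $S_0$, $s$ and their finitely many
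coefficients. Let $\hat T\subset\setC[[s]]$ be the ring of all sums
$\sum_n s^n\tau_n$ with $\tau_n\in T$. It is a quotient of a power series ring in
one variable over $T$, hence an $s$-adically complete noetherian domain.

Let $A_T$ be the $T$-subalgebra generated by the $a_i$. By (\ref{relations}),
$A_T=\sum_\nu T\,b_\nu(a)+sA_T$. By iteration every element of $A_T$ has, in the
completion $\hat A$ of $A$, an expansion $\sum_\nu\tau_\nu b_\nu(a)$ in which
$\tau_\nu\in\hat T$ tends to zero $s$-adically in $\hat T$. Such expansions are
unique, since the $b_\nu(a)$ are a topological basis of $\hat A$ over
$\setC[[s]]$. The set of all these sums is therefore an associative
$\hat T$-algebra $A^\sharp$ which, as a module, is the completion of a free one.
By (\ref{relations}) it reduces modulo $s$ to $B_0\otimes_{S_0}\hat T/s\hat T$,
and its commutator is $s^e\{\,\cdot\,,\cdot\,\}$ modulo $s^{e+1}$.

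Let $S$ be the image of $\hat T$ under $s\mapsto0$. It is finitely generated,
because it is also the image of $T$. Put $B_S=B_0\otimes_{S_0}S$. We exclude the
finitely many prime numbers which lie in a minimal prime ideal over $s\hat T$.
Let $\fm\subset S$ have another residue characteristic $p$, let
$\hat\fm\subset\hat T$ be its preimage, and let $\fq\subset\hat\fm$ be a minimal
prime over $p\hat T$. It has height one, so $s\notin\fq$ by the choice of $p$.
The noetherian local domain $(\hat T/\fq)_{\hat\fm}$ is thus not a field, and it
is dominated by a discrete valuation ring \cite[7.1.7]{EGA}. Completing this ring
and extending its residue field, we obtain a homomorphism $\hat T\to\kappa[[t]]$
with $\kappa$ algebraically closed. It sends $s$ to a nonzero element of
$t\kappa[[t]]$, and modulo $t$ it factors through $S/\fm$. The completed base
change of $A^\sharp$ is the required deformation.
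\eop

The next lemma contains the obstruction. Let $\kappa$ be algebraically closed of
characteristic $p$, let $F$ be the function field of a curve over $\kappa$, and
let $v\neq0$ be a $\kappa$-derivation of $F$. The derivation $v^p$ is a multiple
of $v$ and commutes with $v$. As $\ker v=F^p$, we have
\begin{equation}\label{defg}
  v^p~=~g^p\,v\qquad\mbox{for some }g\in F~~.
\end{equation}

\begin{lemma}\label{obstruction}
  Let $n\geq2$, and let $c_1=1,\ c_2=c,\ c_3,\ldots,c_n\in\kappa$ be linearly
  independent over $\setF_p$. Let $K=F(z_1,\ldots,z_n)$ carry a Poisson bracket
  with
  \begin{equation}\label{toric}
    \{a,b\}=0~,\quad\{z_i,a\}=c_iz_i\,v(a)~,\quad
    \{z_i,z_j\}=\lambda_{ij}z_iz_j\qquad(a,b\in F)~~,
  \end{equation}
  where $\lambda_{ij}\in F$. If $K$ has a deformation $\cA$, then $v(g)=0$.
\end{lemma}

{\bf Proof of the lemma:}
Choose $x\in F$ with $f:=v(x)\neq0$, so that $F$ is separable over $\kappa(x)$.
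A tilde denotes a lift to $\cA$, and $e$ is the order of $\hbar$ in $t$.

{\em (i) A grading of $\cA$.}
Fix $\tilde x$. Let $m(x,f)=\sum_jm_j(x)f^j=0$ be the minimal equation of $f$,
with $m_j\in\kappa[x]$. Its derivative $m_f$ with respect to $f$ is nonzero. So
$\sum_jm_j(\tilde x)\tilde f^j=0$ can be solved by successive approximation. Take
the commutator of this equation with $\tilde x$. It shows that $m_f$ annihilates
the leading coefficient of $[\tilde x,\tilde f]$. Hence
$[\tilde x,\tilde f]=0$.

The operator $N(a)=\hbar^{-1}\tilde f^{-1}[a,\tilde x]$ commutes with left and
right multiplication by $\tilde f$, and it reduces to
$\sum_ic_iz_i\partial_{z_i}$. Put
\[
  \Gamma=\sum_i\setF_p\,c_i\subset\kappa~,\qquad
  K_0=F(z_1^p,\ldots,z_n^p)=K^p[x]~~.
\]
The reduction of $N$ is diagonalizable. By the independence of the $c_i$ its
eigenspace for $\gamma=\sum a_ic_i\in\Gamma$ is
$K_\gamma=z_1^{a_1}\cdots z_n^{a_n}K_0$. Thus
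$\prod_{\gamma\in\Gamma}(N-\gamma)\equiv0$ modulo $t$, and we obtain
$\cA=\bigoplus_\gamma\cA_\gamma$, where $\cA_\gamma$ consists of the elements on
which the powers of $N-\gamma$ tend to zero. We have
$\cA_\gamma/t\cA_\gamma=K_\gamma$ and $(N-\gamma)\cA_\gamma\subset t\cA_\gamma$.
For $a\in\cA_\gamma$ and $b\in\cA_{\gamma'}$,
\[
  (N-\gamma-\gamma')(ab)=(N-\gamma)(a)\,b+a\,(N-\gamma')(b)
      +(\tilde f^{-1}a\tilde f-a)\,N(b)~~,
\]
and $\tilde f^{-1}a\tilde f-a\in t\cA_\gamma$. So $N-\gamma-\gamma'$ maps the
span of $\cA_\gamma\cA_{\gamma'}$ into $t$ times itself. It follows that
$\cA_\gamma\cA_{\gamma'}\subset\cA_{\gamma+\gamma'}$. Note that
$\tilde x\in\cA_0$.

{\em (ii) Two almost commuting automorphisms.}
Let $\cZ$ be the subalgebra of all $b\in\cA_0$ with
$[b,\cA]\subset\hbar^p\cA$. Since $\ad(a^p)=\ad(a)^p$ and $p\Gamma=0$, it contains
the $p$-th powers of all homogeneous elements. Every element of $K^p$ therefore
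lifts to $\cZ$. So $\cZ$ and $\tilde x$ generate $\cA_0$ topologically, and
$\cA_0$ is commutative modulo $\hbar^p$. The reduction of $[a,b]/\hbar^p$ is an
alternating biderivation of $K_0$. It vanishes on $F\times F$, because $F$ is
separable over $\kappa(x)$.

Choose $\tilde z_i\in\cA_{c_i}$ for $i=1,2$. Let
$\sigma_i(a)=\tilde z_ia\tilde z_i^{-1}$ and $\Delta_i=\sigma_i-1$, regarded from
now on as operators on $\cA_0$. Extend $v$ to a $K^p$-linear derivation of $K_0$.
Its kernel is $K^p$, and (\ref{defg}) still holds. By (\ref{comm}) and
(\ref{toric}),
\begin{equation}\label{Delta}
  \Delta_i\equiv\hbar\,c_i\,v\pmod{t\hbar}~,\qquad
  \Delta_i\cZ\subset\hbar^p\cA_0~~.
\end{equation}
The automorphisms $\sigma_1\sigma_2$ and $\sigma_2\sigma_1$ differ by conjugation
with $\tilde z_1\tilde z_2\tilde z_1^{-1}\tilde z_2^{-1}=1+\hbar\ell$, where
$\ell\in\cA_0$ lifts $\lambda_{12}\in F$. By the previous paragraph,
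\begin{equation}\label{almost}
  [\Delta_1,\Delta_2]\,a~\in~
  \begin{cases}
    \hbar^{p+1}\cA_0&\mbox{for all }a\in\cA_0~,\\
    t\hbar^{p+1}\cA_0&\mbox{if $a$ lifts an element of }F~.
  \end{cases}
\end{equation}

{\em (iii) Approximation of $\Delta_2$ by a polynomial in $\Delta_1$.}
Elements of $\cA_0$ act on $\cA_0$ by left multiplication. Consider the operators
\begin{equation}\label{defD}
  D~=~\Delta_2-\sum_{j=1}^{p-1}b_j\Delta_1^j~,\qquad
  b_j\in\cZ~,\quad b_1\in c+t\cZ~~.
\end{equation}
They satisfy $D(1)=0$ and have the following properties:
\begin{enumerate}
  \item $[\Delta_1,D]\equiv[\Delta_1,\Delta_2]$ modulo $t\hbar^{p+1}$. This
  follows from (\ref{Delta}) and the identity
  $[\Delta_1,b]=\Delta_1(b)\,\sigma_1$.

  \item $D$ commutes with $\cZ$ modulo $\hbar^p$, again by (\ref{Delta}).

  \item For $j\leq p$ the $j$-fold commutator of $D$ with $\tilde x$ vanishes
  modulo $\hbar^j$. Indeed, $D$ is an $\cA_0$-linear combination of automorphisms
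  $\sigma\equiv1\pmod\hbar$. Modulo $\hbar^p$ the $j$-fold commutator of $\sigma$
  with $\tilde x$ is $(\sigma(\tilde x)-\tilde x)^j\sigma$.
\end{enumerate}
We show recursively that the $b_j$ can be chosen with $D\equiv0$ modulo
$\hbar^p$. The operator $\Delta_2-c\Delta_1$ vanishes modulo $t^{e+1}$. Suppose
that $D\equiv t^mD_m$ modulo $t^{m+1}$, where $e<m<pe$ and $D_m$ is an operator on
$K_0$. By property 2, $D_m$ is $K^p$-linear. Since $[K_0:K^p]=p$, the operators
$1,v,\ldots,v^{p-1}$ form a $K_0$-basis of the $K^p$-linear endomorphisms of
$K_0$. Write $D_m=\sum_{j<p}\beta_jv^j$. Then $\beta_0=D_m(1)=0$. By property 1
and (\ref{almost}), $D_m$ commutes with $v$, so all $\beta_j$ lie in $K^p$. If $j$
is the largest index with $\beta_j\neq0$, the $j$-fold commutator of $D_m$ with
$x$ is $j!\,\beta_jf^j\neq0$. Property 3 then gives $je\leq m$. So we may add
$t^m\hbar^{-j}\tilde\beta_j$ to $b_j$ for each $j$ with $\beta_j\neq0$, where
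$\tilde\beta_j\in\cZ$. This removes $D_m$. It preserves the form (\ref{defD}),
because $m>e$.

{\em (iv) The term of order $\hbar^p$.}
We now have $D\equiv\hbar^pD_*$ modulo $t\hbar^p$ for a $\kappa$-linear operator
$D_*$ on $K_0$. Property 1 and the second line of (\ref{almost}) give
$vD_*a=D_*va$ for all $a\in F$. Since $vF\subset F$, also $v^pD_*x=D_*v^px$. By
(\ref{defg}) this reads $g^pD_*f=D_*(g^pf)$, that is,
\begin{equation}\label{zero}
  [D_*,g^p]\,f~=~0~~.
\end{equation}
We compute the same commutator directly. Choose $\tilde g\in\cA_0$ and put
$G=\tilde g^p\in\cZ$. We have $\sigma_i(\tilde g)=\tilde g+\hbar y_i$, where $y_i$
lifts $c_iv(g)$. The two summands commute modulo $\hbar^{p+1}$. Hence
$\sigma_i(G)\equiv G+\hbar^py_i^p$ modulo $\hbar^{p+1}$, and
\[
  [\Delta_i,G]~\equiv~\hbar^p\,c_i^p\,v(g)^p\pmod{t\hbar^p}~~.
\]
The terms of (\ref{defD}) with $j\geq2$ commute with $G$ modulo $\hbar^{p+1}$,
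and $b_1\equiv c$ modulo $t$. We conclude that
\[
  [D_*,g^p]~=~(c^p-c)\,v(g)^p~~.
\]
Since $c\notin\setF_p$, comparison with (\ref{zero}) gives $v(g)=0$.
\eop

We are now able to prove the theorem, beginning with the degeneration. Let
$z_1,z_2\in\fn$ lift eigenvectors of $\xi=\{\,\cdot\,,x\}$ with eigenvalues $f$ and
$cf$. By the Jacobi identity the class of $\{z_1,z_2\}$ in $\fn/\fn^2$ lies in the
eigenspace of $\xi$ for $(1+c)f$, which is zero. Hence
$\{\fn^a,\fn^b\}\subset\fn^{a+b}$ for all $a,b\geq0$, and
$\mathrm{gr}_\fn R=F[z_1,z_2]$ inherits a bracket of degree zero. This bracket
vanishes on $F\times F$. It satisfies $\{z_i,a\}=c_iz_iv(a)$ with
$(c_1,c_2)=(1,c)$, since both sides are derivations in $a\in F$ which agree on
$x$. The Jacobi identity in $F[z_1,z_2]$ gives
$\xi\{z_1,z_2\}=(1+c)f\{z_1,z_2\}$. The eigenvalues of $\xi$ on
$z_1^2,z_1z_2,z_2^2$ are $2f,(1+c)f,2cf$, so $\{z_1,z_2\}=\lambda z_1z_2$ with
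$\lambda\in F$. The graded bracket thus has the form (\ref{toric}).

Choose an affine open set $U\subset X$ such that $Y\cap U$ is nonempty and
smooth, with ideal $I=(z_1,z_2)$. By hypothesis and by localization,
$\cO(U)[1/h]$ has an algebraic quantization for some $h\neq0$. Let $k$ be the
order of $h$ along $Y$, and apply Lemma \ref{degenerate} to
\[
  \cR~=~\cO(U)\big[\,s,~z_1/s,~z_2/s,~(h/s^k)^{-1}\big]~~.
\]
The algebra $B=\cR/s\cR$ is $\cO(Y\cap U)[z_1,z_2]$ with the initial form of $h$
inverted. So $B$ is a domain with field of fractions $F(z_1,z_2)$ and bracket
(\ref{toric}), and it has an algebraic quantization of some order.

Apply Lemma \ref{reduce} to $B$. We take $S$ so large that $c$, $\lambda$, the
projective curve and the zeros and poles of $\theta$ are defined over $S$, with
good reduction and unchanged orders at all maximal ideals. We also let the
nonzero residues of $\theta$ be units of $S$. The reduction of $B$ is then a
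domain whose field of fractions has the form (\ref{toric}). Let $\fm$ have large
residue characteristic $p$, and assume $c\notin\setF_p$ modulo $\fm$.
Localization and Lemma \ref{obstruction} give $v(g)=0$ for the reduction of $v$.

To interpret this we use the Cartier operator $C$. The identity
\[
  \big((C\theta)(v)\big)^p~=~\theta(v^p)-v^{p-1}\big(\theta(v)\big)
\]
(see \cite[\S7.1]{Katz}) and $\theta(v)=1$ give $C\theta=g\,\theta$. For $p$
larger than the orders of the poles of $\theta$, the form $C\theta$ has at most
simple poles. They lie among the poles of $\theta$, and a residue $r$ of $\theta$
is replaced by $r^{1/p}$. The degree of $g$ is therefore at most the number of
zeros of $\theta$, counted with multiplicity, which is less than $p$ for large
$p$. But $v(g)=0$ says that $g$ is a $p$-th power. So $g$ is constant. If $\theta$
has a nonzero residue, then $g\neq0$ and $\theta=g^{-1}C\theta$. In this case
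\begin{equation}\label{modp}
  \mbox{all poles of $\theta$ are simple, and modulo $\fm$ all ratios of residues
  lie in }\setF_p~.
\end{equation}
The second assertion holds because $r^{1/p}=gr$ for every residue $r$.

It remains to choose $\fm$. We claim that for $c,\rho\in S\setminus\setQ$ there
are maximal ideals of arbitrarily large residue characteristic $p$ modulo which
neither $c$ nor $\rho$ lies in $\setF_p$. First specialize $S$ into a number field
so that both remain irrational. For an algebraic number this is automatic. A
transcendental one is nonconstant on each component of
$\mathrm{Spec}(S\otimes\setC)$, hence nonreal on a dense open set for the
Euclidean topology, and the algebraic points are dense. Next pass to a Galois
closure. A group is not the union of two proper subgroups, so some element of the
Galois group moves both $c$ and $\rho$. By Chebotarev's theorem it is the
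Frobenius element of infinitely many primes, and almost all of these have the
required property.

Suppose that $\theta$ has a nonzero residue. The claim with $\rho=c$ and
(\ref{modp}) show that all poles are simple. If a ratio $\rho$ of residues were
irrational, the claim would contradict (\ref{modp}). This proves Theorem
\ref{main}.
\eop

Theorem \ref{main} gives a necessary condition, and we do not know a criterion
for all polynomial Poisson structures. It says nothing about integrable
structures, for which the two eigenvalues have sum zero. For the brackets which
are linear in the directions transversal to a line and have the form below, the
condition is also sufficient:

\begin{theorem}\label{family}
  Let $0\neq f\in\setC[x]$ and $c\in\setC$. The algebra $\setC[x,z_1,z_2]$ with
  \[
    \{z_1,x\}=f(x)\,z_1~,\quad\{z_2,x\}=c\,f(x)\,z_2~,\quad\{z_1,z_2\}=0
  \]
  has an algebraic quantization if and only if one of the following holds:
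  \begin{enumerate}
    \item $c$ is rational.
    \item $f=a(x-x_0)^m$ for some $m\geq0$.
    \item The roots $x_j$ of $f$ are simple, and all ratios $f'(x_i)/f'(x_j)$ are
    rational.
  \end{enumerate}
\end{theorem}

{\bf Proof:}
For irrational $c$ apply Theorem \ref{main} to the $x$-axis. Its second
alternative gives case 3. In the first alternative $\dD x/f=\dD u$ for a rational
function $u$. We may assume that $f$ has degree $d\geq2$, with $r$ distinct roots.
Then $u$ has degree $d-r$, and $u-u(\infty)$ vanishes at infinity to order $d-1$.
So $r=1$, which is case 2.

For the converse put $(c_1,c_2)=(1,c)$. Let $\sigma_1,\sigma_2$ be commuting
automorphisms of $\setC[x][[\hbar]]$ with
$\sigma_i\equiv1+\hbar c_if\partial_x$ modulo $\hbar^2$. The completed skew
polynomial ring with $z_iy=\sigma_i(y)z_i$ and $z_1z_2=z_2z_1$ is a formal
quantization. We use the test given after the definition.

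If $c=b/a$ with integers $a>0$ and $b$, let $\sigma(x)=x+\hbar f/a$ and take
$\sigma_1=\sigma^a$, $\sigma_2=\sigma^b$. For $k\geq0$ we have
$\sigma^k(x)\in x+\hbar\,\setC[\hbar,x]$. So $x,z_1,z_2$ generate an algebraic
quantization; for $b<0$ use the relation $xz_2=z_2\,\sigma^{-b}(x)$.

In the other two cases take $\sigma_i=\exp(\hbar c_if\partial_x)$ and write
$\sigma_i(x)=x+\hbar fw_i$. It suffices to show that
\begin{equation}\label{w}
  w_i~\in~c_i+\hbar\,\setC[[\hbar]][x,w_i]~~,
\end{equation}
since then $x,w_1,w_2,z_1,z_2$ generate an algebraic quantization. For constant
$f$ we have $w_i=c_i$. For $f=a(x-x_0)^m$ with $m\geq2$ put $y=a(x-x_0)^{m-1}$.
The flow translates $(x-x_0)^{1-m}$ by a constant, which gives
\[
  (1+\hbar yw_i)^{m-1}\big(1-(m-1)\hbar c_iy\big)~=~1~~.
\]
Subtracting $1$ and dividing by $(m-1)\hbar y$ we obtain (\ref{w}). In case 3 with
nonconstant $f$, which includes $m=1$, write
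$1/f=\gamma\sum_jn_j/(x-x_j)$ with integers $n_j$ and a constant $\gamma$. Put
$f_j=f/(x-x_j)$. The flow multiplies $\prod_j(x-x_j)^{n_j}$ by a constant, which
gives
\[
  \prod_j(1+\hbar f_jw_i)^{n_j}~=~\exp(\hbar c_i/\gamma)~~.
\]
Clear denominators and divide the difference of the two sides by $\hbar$. Since
$\sum_jn_jf_j=1/\gamma$, we again obtain (\ref{w}).
\eop

The obstruction survives the removal of the points where the rank drops. It also
occurs in higher dimensions and for symplectic varieties:

\begin{theorem}\label{symplectic}
  Let $n\geq2$, let $\ell>n$ be a prime, $\zeta$ a primitive $\ell$-th root of
  unity and $(\lambda_{ij})$ an antisymmetric complex matrix. No finitely
  generated Poisson algebra with field of fractions $\setC(x,z_1,\ldots,z_n)$ and
  bracket
  \[
    \{z_i,x\}=\zeta^{i-1}x^2(1+x)\,z_i~,\qquad\{z_i,z_j\}=\lambda_{ij}z_iz_j
  \]
  has an algebraic quantization. In particular there are polynomial Poisson
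  structures in every dimension $\geq3$, and smooth affine symplectic varieties
  in every even dimension $\geq4$, which have none.
\end{theorem}

{\bf Proof:}
The bivector has constant coefficients in the commuting vector fields
$v=x^2(1+x)\partial_x$ and $z_i\partial_{z_i}$, so it is Poisson. Suppose that an
algebraic quantization exists, and apply Lemma \ref{reduce} with $\zeta\in S$. The
ring $S$ has maximal ideals of every large residue characteristic. By Dirichlet's
theorem there are arbitrarily large primes $p$ which are primitive roots modulo
$\ell$. For these the reduction of $\zeta$ has degree $\ell-1\geq n$ over
$\setF_p$. So $1,\zeta,\ldots,\zeta^{n-1}$ are linearly independent over
$\setF_p$, and Lemma \ref{obstruction} gives $v(g)=0$. As before this implies
(\ref{modp}) for the form $\theta=\dD x/(x^2(1+x))$, which has a nonzero residue.
But this form has a double pole, a contradiction.

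For odd $n$ take $\lambda_{23}=\lambda_{45}=\ldots=\lambda_{n-1,n}=1$, and
$\lambda_{ij}=0$ for all other $i<j$. The top exterior power of the bivector is
then a nonzero constant multiple of
$v\wedge z_1\partial_{z_1}\wedge\ldots\wedge z_n\partial_{z_n}$. Hence the
bracket is symplectic on the affine variety $x(1+x)z_1\cdots z_n\neq0$.
\eop

\end{document}
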